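\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bn}{\mathbf n}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
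\newcommand{\Err}{\mathrm{Err}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title[Nonlinear stability of planar Riemann solutions in $\R^3$]{Nonlinear stability and time-decay rates of planar Riemann solutions for the full compressible Navier--Stokes--Fourier system in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35Q30, 35L65; Secondary 76N10, 35B40.}
\keywords{Navier--Stokes--Fourier system, Riemann problem, composite waves, nonlinear stability, adjoint energy estimates.}

\begin{document}

\begin{abstract}
We prove that every sufficiently weak planar Riemann solution with no jump of the tangential velocity is nonlinearly stable for the Navier--Stokes--Fourier system of an ideal polytropic gas in the whole space $\R^3$. The Riemann solution consists of a contact discontinuity and two acoustic waves, each of which may be a shock or a rarefaction. No relation between the three strengths is assumed. Given $\eta>0$ and sufficiently weak waves, the planar solution starting from a well separated viscous composite wave converges uniformly to that wave, with shifted shocks, at the rate $t^{-1/2+\eta}$. Every perturbation that is small in $L^1(\R^3)\cap H^3(\R^3)$ gives a global strong solution that converges at the same rate. No zero-mass condition is imposed.
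\end{abstract}

\maketitle

\section{Introduction}

\subsection{The physical system and background}

We consider a viscous, heat-conducting ideal gas filling $\R^3$. Its density, velocity and temperature $U=(\rho,u,\theta)$ satisfy
\begin{equation}\label{NSF}
\left\{\begin{aligned}
&\rho_t+\Div(\rho u)=0,\\
&(\rho u)_t+\Div(\rho u\otimes u)+\nabla p=\Div\tau[\nabla u],\\
&E_t+\Div((E+p)u)=\Div(\tau[\nabla u]u+\kappa\nabla\theta).
\end{aligned}\right.
\end{equation}
Here $p=R\rho\theta$, $E=\rho(c_v\theta+|u|^2/2)$, $c_v=R/(\gamma-1)$, and $\tau[G]=\mu(G+G^\top)+\lambda_v(\operatorname{tr}G)I$. The constants satisfy $\gamma>1$, $R,\mu,\kappa>0$ and $2\mu+3\lambda_v\ge0$. We write
\[
\nu=2\mu+\lambda_v,\quad c_p=\gamma c_v,\quad \kappa_p=\kappa/c_p,\quad \mathbf U=(\rho,\rho u,E),\quad x=(x_1,x_\perp),\quad \bn=(1,0,0).
\]

When the gas is in different states at $x_1=\pm\infty$, one expects it to approach the viscous version of the Riemann solution joining them. In one dimension this was proved for shocks in \cite{Goodman,KM}, for rarefactions in \cite{MN86,LX}, and for contact waves in \cite{HMX}. Superpositions were treated in \cite{HM,HLM,HL}. The pattern made of a rarefaction, a contact wave and a shock was settled by Kang, Vasseur and Wang \cite{KVW}. For that pattern, Chen \cite{Chen} obtained the uniform rate $t^{-1/12}$ under $H^2$ perturbations. In the channel $\R\times\mathbb T^2$, where a Poincar\'e inequality controls the transverse modes, planar waves were studied in \cite{LWW,WW,DHLX25}.

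In the whole space, planar shocks were known to be stable under a spectral hypothesis; see \cite{Zumbrun}. Unconditional theorems for \eqref{NSF} are recent. Huang and Xu \cite{HX} treated a weak shock. Huang, Li, Wu and Xu \cite{HLWX} and Li and Liu \cite{LL} treated a weak contact wave. Duan, Huang, Li and Xu \cite{DHLX} treated a weak rarefaction, for weighted perturbations with zero mass, momentum and energy, and obtained the rate $t^{-11/25}$.

Each of these whole-space theorems concerns a single wave, so the right state has to lie on a wave curve through the left state. We know of no earlier whole-space result for \eqref{NSF} that covers an open set of planar end states. In this paper we treat all pairs of nearby planar end states.

\subsection{Formulation of the planar wave and main result}

Fix $U_*=(\rho_*,0,\theta_*)$ with $\rho_*,\theta_*>0$, and let $U_\pm=(\rho_\pm,u_\pm\bn,\theta_\pm)$ satisfy $|U_\pm-U_*|\le\delta$. We describe planar flows in the mass coordinate $y$ by $V=(p,u,S)$, where
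\[
v=1/\rho,\qquad S=c_v\log\theta+R\log v,\qquad c_L=\sqrt{\gamma p/v}.
\]
The characteristic speeds are $\lambda_\pm=\pm c_L$ and $\lambda_0=0$. Let $c_*$ be the value of $c_L$ at $U_*$.

The Riemann solution has three waves, indexed by $j\in\{-,0,+\}$. After a Galilean transformation its middle states are $V^m_\pm=(p_m,0,S^m_\pm)$. Let $\Sigma_j$ be the set of speeds $y/t$ occupied by wave $j$. An acoustic wave of zero strength is counted as a rarefaction. We use the following viscous profiles.
\begin{enumerate}
\item If wave $j$ is a rarefaction, let $\lambda^R(\xi)$ be the point of $\Sigma_j$ nearest to $\xi$, and let $\varphi\ge0$ be an even mollifier supported in $[-1,1]$. Then $\bar V^j(t,y)$ is the state on the rarefaction curve at which $\lambda_j$ equals
\[
\bar\lambda(t,y)=\int\varphi(s)\,\lambda^R\bigl((y-s\sqrt t)/t\bigr)\,ds.
\]
\item If wave $j$ is a shock of speed $\sigma_j$, then $\bar V^j$ is the viscous shock profile evaluated at $y-\sigma_jt-X_j$, where $X_j$ is a shift.
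\item The contact wave $\bar V^0=(p_m,\bar u^0,\bar S^0)$ is given by the self-similar solution $\bar v^0(y/\sqrt t)$ of $v_t=\kappa_p(\log v)_{yy}$ that joins the middle states, with $\bar u^0=\kappa_p(\log\bar v^0)_y$.
\end{enumerate}
The composite wave is $\bar V=\bar V^-+\bar V^0+\bar V^+-V^m_--V^m_+$. We denote it by $\bar U(t,y)$ in the variables $(\rho,u\bn,\theta)$.

We start at a time $t_0$, which measures the separation of the waves. Let $V(t,y)$ be the planar solution with $V(t_0)=\bar V(t_0)$ and zero initial shifts. Its Eulerian form is $U_b(t,x_1)$. The mass coordinate $y=Y(t,x_1)$ is defined by $Y_{x_1}=\rho_b$, $Y_t=-\rho_bu_b$, $Y(t_0,0)=0$.

\begin{theorem}\label{thm:main}
Fix the physical constants, $U_*$, and $0<\eta\le1/100$. There is $\delta>0$ such that the following holds for all $U_\pm$ as above and all sufficiently large $t_0$.

The planar solution is global and smooth. There are shifts $X_j(t)$ with $|X_j(t)|\le C_0t^\eta$ such that
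\begin{equation}\label{main1}
\|V(t)-\bar V(t)\|_{L^\infty(\R)}+t^{-1/4}\|V(t)-\bar V(t)\|_{L^2(\R)}\le C_0t^{-1/2+\eta}.
\end{equation}

There is also $\varepsilon_*>0$ with the following property. If
\[
\varepsilon=\|f_0\|_{L^1(\R^3)}+\|f_0\|_{H^3(\R^3)}\le\varepsilon_*,
\]
then \eqref{NSF} with $\mathbf U(t_0)=\mathbf U_b(t_0)+f_0$ has a unique global strong solution with positive density and temperature. The difference $Z=U-U_b=(Z_\rho,Z_u,Z_\theta)$ satisfies
\[
Z\in C([t_0,\infty);H^3),\qquad \nabla(Z_u,Z_\theta)\in L^2_{\rm loc}([t_0,\infty);H^3),
\]
and
\begin{equation}\label{main2}
\|Z(t)\|_{L^\infty(\R^3)}\le C_0\varepsilon t^{-1/2+\eta},\qquad
\sup_{x\in\R^3}\bigl|U(t,x)-\bar U(t,Y(t,x_1))\bigr|\le C_0t^{-1/2+\eta}.
\end{equation}
The constants $C_0$ and $\varepsilon_*$ may depend on $U_\pm$ and $t_0$, but not on $t$ or $f_0$.
\end{theorem}

\begin{remark}
The theorem covers all four combinations of acoustic waves, and any of the three strengths may vanish. The shifts are those of the planar flow and do not depend on $f_0$. As in \cite{DHLX,HLWX}, the planar flow starts from a prescribed smooth profile. We make no claim about strong waves or about a jump of the tangential velocity.
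\end{remark}

\subsection{Main difficulties}

\subsubsection{The three waves require different norms}
Compression in a shock has the good sign in $\dot H^{-1}$ and the bad sign in $L^2$. In a rarefaction the signs are reversed, and the $\dot H^{-1}$ norm may grow like $t^{1/2}$. The known estimates for a contact wave are at the $L^2$ level. Sound travels between the layers at all times, so these estimates cannot simply be patched together.

\subsubsection{The entropy gradient}
The perturbed velocity displaces the contact layer, whose entropy gradient has size $\delta t^{-1/2}$. Gronwall's inequality gives only $e^{C\delta\sqrt t}$. In \cite{DHLX} the entropy gradient is $O(t^{-1}\log t)$, and a logarithmic weight compensates for it. Here the weight must be a power of $t$, and too large a power destroys the nonlinear estimate.

\subsubsection{Slow convergence of the planar wave}
A planar residual is not square integrable on $\R^3$, so one has to perturb the exact solution $V$. A direct estimate then involves $\int\|V-\bar V\|_{L^\infty}^2dt$, which diverges even at the diffusive rate $t^{-1/2}$.

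\subsection{Main ideas and proof outline}

\subsubsection{The planar wave}
We show that each characteristic component of $V-\bar V$ is almost $O(t^{-1/2})$ in $L^2$ away from its own wave. At a shock we estimate the total flux in the shock frame. This flux vanishes on every translate of the profile, and it solves an equation to which Goodman's weighted estimate \cite{Goodman} applies. Its derivative is the time derivative of the solution, a quantity that is also central in \cite{BB}. The derivative corrections that diagonalize the viscosity, the use of $L^1$ and Nash estimates, and the use of a one-sided slope bound follow \cite{DHLX}.

\subsubsection{The adjoint energy}
We estimate the gradient of the solution of the adjoint system. The gradient variables, and the argument in the acoustic layers, come from the potential energies of \cite{HX,DHLX}. In the adjoint formulation no elliptic operator has to be inverted, so we may add local multipliers freely.

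\subsubsection{The contact layer}
The sound speed is monotone across the layer, and it therefore deflects even grazing sound waves. A multiplier of Morawetz type \cite{Morawetz} turns this into dissipation. With it we can give the adjoint entropy, sound and vorticity the approximate weights $t^{1/2}$, $1$ and $t^{-1/2}$. Unequal weights for the entropy were used, at the $L^2$ level, in \cite{HLWX,LL}. The resulting norm grows only like $t^{1/2+}$, as it does for a single rarefaction. The nonlinear terms lose $t^{1/4}$, while transverse diffusion gains $t^{1/2}$.

Section~\ref{sec:planar} constructs the planar wave. Section~\ref{sec:adjoint} proves the adjoint estimate. Section~\ref{sec:global} completes the proof of Theorem~\ref{thm:main}.

\subsection{Notation}

We fix $\beta\ll\eta$, then $\epsilon\ll\beta$, and put $\epsilon_1=\epsilon/100$. The multipliers in the energies are chosen next, then $\delta$, then $U_\pm$, and finally $t_0$.

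The constants $C,c>0$ do not depend on $\delta$, $U_\pm$ or $t_0$. The constants $C_\delta,c_\delta$, and those implicit in $\lesssim$, may depend on $\delta$ and $U_\pm$, but not on $t_0$. The constant $C_0$ may also depend on $t_0$. The symbol $o(1)$ refers to $t_0\to\infty$, uniformly in $t\ge t_0$. From now on $t^{a+}$ means $t^{a+n_0\epsilon}$, where $n_0$ denotes an absolute constant.

We write $\|\cdot\|$ for the $L^2$ norm, $\langle s\rangle=(1+s^2)^{1/2}$, and $\xi=y/t$. The \emph{central region} is $|\xi|\le c_*/2$, and the \emph{exterior region} is $|\xi|\ge c_*/8$. We fix a smooth even function $\chi(\xi)$, nonincreasing in $|\xi|$, equal to $1$ for $|\xi|\le c_*/8$ and to $0$ for $|\xi|\ge c_*/4$. Arguments for the forward wave apply to the backward wave by reflection.

\section{Construction and decay of the planar wave}\label{sec:planar}

In mass coordinates the planar equations are
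\begin{equation}\label{lag}
\begin{gathered}
p_t+c_L^2u_y=\frac{\gamma-1}v\mathcal Q,\qquad u_t+p_y=\nu\Bigl(\frac{u_y}v\Bigr)_y,\qquad S_t=\frac{\mathcal Q}\theta,\\
\mathcal Q=\kappa\Bigl(\frac{\theta_y}v\Bigr)_y+\frac{\nu u_y^2}v=\kappa_p\Bigl(\frac pRS_y+p_y\Bigr)_y+\frac{\nu u_y^2}v.
\end{gathered}
\end{equation}

\subsection{The profiles and the a priori assumptions}

We use the following properties of the profiles.

For a rarefaction, the definition gives $0\le\bar\lambda_y\le1/t$. The functions $\bar\lambda_{yy}$ and $\bar\lambda_t+\bar\lambda\bar\lambda_y$ are supported within $\sqrt t$ of the edges of the fan, and their $k$th derivatives are $O(t^{-(k+3)/2})$. In particular $\|\bar V^j_y\|\le Ct^{-1/2}$.

The contact profile is monotone \cite{HMX}. Put $\fg=|\bar S^0_y|$. The profile equation gives, for $i+k\ge1$,
\begin{equation}\label{contact}
\fg\le C\delta t^{-1/2}e^{-cy^2/t},\qquad
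|\partial_t^i\partial_y^k\bar S^0|\le C\fg\,t^{1/2-i-k/2}\langle y/\sqrt t\rangle^{2i+k}.
\end{equation}

A weak forward shock of strength $\delta_S$ has a profile that converges exponentially to its end states, where $|c_L-\sigma_+|\approx\delta_S$. In the plane $(u,\theta)$ the profile runs from a saddle to a stable node. Along it,
\begin{equation}\label{shock}
-\partial_yc_L\approx-u_y\approx|V_y|>0,\qquad
|S_y|+|p_y-c_Lu_y|+|\partial_y^kV|\le C_k\delta_S|V_y|\quad(k\ge2),
\end{equation}
and $|V_y|\le C\delta_S^2$. See \cite{Gilbarg,KM,KVW}; the bounds for $k\ge3$ follow by differentiating the profile equation.

Near one wave the other two profiles are exponentially close to constants. We omit these tails below. With zero shifts, the $k$th derivative of the residual of $\bar V$ in \eqref{lag} is $O(t^{-5/4-k/2})$ in $L^2$.

Let $g=V-\bar V=(g_p,g_u,g_0)$. Its acoustic components are
\[
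g_\pm=g_u\pm\bigl(I(p,\bar S)-I(\bar p,\bar S)\bigr),\qquad I(p,S)=\int_{p_m}^p\frac{dp'}{c_L(p',S)}.
\]
For a shock we define $X_j(t)$ by $g_u(t,\sigma_jt+X_j)=0$. The implicit function theorem applies as long as $g_y$ is small. Put
\begin{gather*}
\ell=t^{1-\epsilon},\qquad \cO=\{y:|y-\sigma_jt|\ge\ell\text{ for every shock }j\},\\
\varrho_j=\begin{cases}1,&\text{if wave $j$ is a shock},\\ \bigl(\dist(\xi,\Sigma_j)-t^{-1/10}\bigr)_+,&\text{otherwise}.\end{cases}
\end{gather*}
Fix integers $N\ge10/\epsilon$ and $m\gg N/\epsilon_1$. We work on an interval $[t_0,t_*]$ on which
\begin{equation}\label{boot}
\|g\|\le\ell^{-1/4},\qquad \|g\|_{L^\infty}+\sum_j\|\varrho_jg_j\|\le\ell^{-1/2},\qquad |X_j|\le\sqrt t,\qquad \|V_y\|_{H^m}\le\sqrt\delta.
\end{equation}

\begin{proposition}\label{prop:planar}
The planar solution is global, \eqref{boot} holds for all $t\ge t_0$, and $|X_j|\lesssim t^{2\epsilon_1}$.
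\end{proposition}

This gives \eqref{main1}. By local existence \cite{Kawashima}, it suffices to improve each inequality in \eqref{boot}.

\subsection{Derivative estimates}

\begin{lemma}\label{lem:deriv}
Under \eqref{boot} we have $\|V_y\|_{H^m}\le C\delta$. For $|y|\ge Ct$, the function $g$ and its derivatives up to order $N$ are $O(e^{-c_\delta|y|})$. With $L=\ell t^{-5\epsilon_1}$,
\begin{equation}\label{tower}
\|\partial_y^kg\|_{L^2(\cO)}\lesssim\ell^{-1/4}L^{-k/2},\qquad k\le N.
\end{equation}
Moreover, for $k\le6$ and every interval $K\subset\cO$ of length at least $\sqrt t$,
\begin{equation}\label{bern}
\|\partial_y^kg_j\|_{L^2(K)}+t^{1/4}\|\partial_y^kg_j\|_{L^\infty(K)}\lesssim t^{-k/2+}\|g_j\|_{L^2(K)}+t^{-5}.
\end{equation}
\end{lemma}

\begin{proof}
\textit{Step 1: Uniform bounds.}
The energy method of \cite{MN80}, applied to the differentiated equations, gives a functional $E\approx\|V_y\|_{H^m}^2$ with $E'+cE\le C\|V_y\|^2$. Interpolation gives $\|g_y\|=o(1)$. Hence $\|V_y\|\le C\delta$, and the first assertion follows.

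Multiply the relative entropy identity with respect to $U_\pm$ by $e^{c_\delta(\pm y-C_1t)}$. For large $C_1$, the time derivative of this weight dominates the flux terms, so the weighted entropy stays bounded. Interpolation then gives the exponential decay for $|y|\ge2C_1t$.

Since $m$ is large, interpolation with the $H^m$ bound also gives
\begin{equation}\label{cheap}
\|\partial_y^{i+1}g\|_{L^2(K)}\le Ct^{\epsilon_1}\|\partial_y^ig\|_{L^2(K)}+Ct^{-3N}\|\partial_y^mg\|_{L^2(K)}
\end{equation}
for $i\le N+2$ and $|K|\ge1$.

\step{Step 2: The localized equation.}
In this step and the next we set $X_j=0$ in $\bar V$ and $g$. Let $\varphi_*$ be a cutoff at scale $\ell$ that equals $1$ within $\ell/2$ of each shock and vanishes on $\cO$. Put $\chi_*=t^{-2N\varphi_*}$. Its logarithmic derivatives are $O(\ell^{-1}\log t)$. Within $\ell/2$ of a shock, the integrals below are $O(t^{1-4N})$. Elsewhere the shock profile is exponentially close to a constant. We may therefore ignore the shocks.

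Write $g^{(i)}=\partial_y^ig$ and $G_k=\sum_{i\le k}\ell^{-(k-i)/2}\|\chi_*g^{(i)}\|$. We have
\[
g_t+\bar Ag_y-\bar Bg_{yy}=F,\qquad \bar Ag=(\bar c_L^2g_u,\,g_p,\,0),
\]
with coefficients evaluated at $\bar V$. The function $F$ consists of the residual and of smooth multiples of
\[
gg_y,\quad g(\bar p,\bar u)_y,\quad gg_{yy},\quad g_y^2,\quad g_y\bar V_y,\quad g\bar V_{yy},\quad g\bar V_y^2.
\]
Moser's inequality on intervals of length $\sqrt\ell$ and \eqref{boot} give
\[
\|\chi_*\partial_y^iF\|\lesssim\ell^{-1/2}(G_{i+1}+G_{i+2})+t^{-5/4-i/2}.
\]
The commutators with $\bar B$, and with the rarefaction part of $\bar A$, obey the same bound.

\step{Step 3: The energy hierarchy.}
Let $\bar H=\operatorname{diag}(\bar c_L^{-2},1,\bar\theta/c_p)$. The matrix $\bar H\bar A$ is constant and symmetric. The matrix $\bar H\bar B$ is symmetric, with quadratic form $\nu\,du^2/\bar v+\kappa\,d\theta^2/(\bar v\bar\theta)$. Also $|\bar H_t|\le C/t$. For a small $\gamma_0>0$ and $\psi=t^{-1/2}\langle y/\sqrt t\rangle^{-2}$, put
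\begin{align*}
E_k&=\int\chi_*^2\Bigl(\sum_{i=k}^{k+1}g^{(i)}\cdot\bar Hg^{(i)}+\gamma_0g_u^{(k)}g_p^{(k+1)}-\gamma_0^2\arctan\frac y{\sqrt t}\,g_p^{(k)}g_u^{(k)}\Bigr)dy,\\
D_k&=\int\chi_*^2\bigl(|g^{(k+1)}|^2+\psi|(g_p,g_u)^{(k)}|^2\bigr)dy,\qquad D_{-1}=\|\chi_*g\|^2.
\end{align*}
The first cross term supplies the dissipation of $g_p^{(k+1)}$, and the second supplies the term with $\psi$.

The contact part of $[\partial_y^k,\bar A]g_y$ has only a pressure component. It is bounded by $C\delta\psi\sum_{i=1}^kt^{-(i-1)/2}|g_u^{(k+1-i)}|$, so the $\psi$ terms control it. At order $k+1$ it is bounded in norm by $C\ell^{-1/2}G_{k+1}$. By \eqref{cheap} we may replace $G_{k+2}$ and $G_{k+3}$ by $Ct^{2\epsilon_1}G_{k+1}$. Young's inequality now gives
\[
E_k'+cD_k\lesssim t^{4\epsilon_1}\sum_{i=1}^{k+1}\ell^{-i}D_{k-i}+t^{-3/2-k}.
\]
Since $E_k\le C(D_{k-1}+D_k)$, the sum $E=\sum_{k\le N}L^kE_k$ satisfies $E'+cL^{-1}E\lesssim L^{-1}\ell^{-1/2}$. As $E(t_0)=0$, this proves \eqref{tower}. Interpolation between the orders $0$ and $N$, at the frequency $t^{-1/2+2\epsilon}$, gives \eqref{bern}.
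\end{proof}

We shall use \eqref{bern} and \eqref{boot} in the following form:
\begin{equation}\label{sizes}
\|\partial_y^kg_j\|+t^{1/4}\|\partial_y^kg_j\|_{L^\infty}\lesssim
\begin{cases}t^{-1/4-k/2+}&\text{on }\cO,\\ r^{-1}t^{-1/2-k/2+}&\text{on }\cO\cap\{\varrho_j\ge r\},\ 0<r\le1.\end{cases}
\end{equation}

\subsection{Diffusive corrections and the acoustic slopes}

On $\cO$, let $\cR$ denote any finite sum of the following expressions, multiplied by smooth functions of $(V,\bar V)$:
\begin{enumerate}
\item products of derivatives of $V$ and $\bar V$ of total order three or four;
\item one of $V_y,\bar V_y,g^2$ times one of $p_y,u_y,(p-p_m)\bar S_y$;
\item $gp_{yy}$, $gu_{yy}$, $g^2S_{yy}$ and $(p-p_m)\bar S_{yy}$.
\end{enumerate}
In the central region, \eqref{sizes} gives $p-p_m=O(t^{-3/4+})$ and $(p_y,u_y)=O(t^{-1})$. Substituting $V=\bar V+g$ and using \eqref{sizes} again, we find
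\begin{equation}\label{rem}
|\cR|\lesssim t^{-3/2}e^{-cy^2/t}+\cR_1,\qquad \|\cR_1\|\lesssim t^{-3/2},\qquad \|\cR\|_{L^1}\lesssim t^{-1}.
\end{equation}

Put $\hat c=c_L(p,\bar S)$ and
\[
\nu_1=\frac{\nu+(\gamma-1)\kappa_p}{2v},\qquad \nu_2=\frac{\nu-(\gamma-1)\kappa_p}{2v},\qquad
\hat u=u-\frac{\kappa_p}{c_p}S_y,\qquad \vartheta=v\Bigl(\frac p{p_m}\Bigr)^{1/\gamma}.
\]
Thus $\vartheta$ is a constant multiple of $e^{S/c_p}$. Define
\begin{gather*}
r^0_\pm=\hat u\pm I(p,\bar S),\qquad r_\pm=r^0_\pm\mp\frac{\nu_2}{2\hat c}\partial_yr^0_\mp,\qquad \bar r_\pm=\bar u-\bar u^0\pm I(\bar p,\bar S),\\
z_\pm=r_\pm-\bar r_\pm,\qquad z_0=\vartheta-\bar\vartheta+\frac{\kappa_p\vartheta}{c_p\theta}u_y.
\end{gather*}
On $\cO$ the function $\bar r_\pm$ varies only in a rarefaction of its own family, and it vanishes in the central region. Up to a positive factor when $j=0$, the functions $z_j$ and $g_j$ differ by $O(t^{-1/2})$ in $L^2(\cO)$, and $z_j$ satisfies \eqref{sizes}. In the central region, $\|z_\pm-g_\pm\|\lesssim t^{-3/4+}$.

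\begin{lemma}\label{lem:normal}
On $\cO$, with $a_0=(c_L^2-\hat c^2)/(2\hat c)=O(g_0)$,
\begin{align}
(\partial_t+\lambda_\pm\partial_y-\nu_1\partial_y^2)r_\pm&=\mp a_0\partial_yr_\mp+\frac{\hat c}{4c_p}\bar S_y(r_+-r_-)+\cR,\label{req}\\
\partial_tz_0-\partial_y^2(\nu_0z_0)&=\cR,\qquad \nu_0=\kappa_p\Bigl(\frac p{p_m}\Bigr)^{1/\gamma}\frac{\log\vartheta-\log\bar\vartheta}{\vartheta-\bar\vartheta}.\label{zeq}
\end{align}
\end{lemma}

\begin{proof}
Since $(\gamma-1)p/(Rv)=c_L^2/c_p$, the equations \eqref{lag} give
\[
p_t+c_L^2\hat u_y=\frac{(\gamma-1)\kappa_p}vp_{yy}+\cR,\qquad \hat u_t+p_y=\frac\nu v\hat u_{yy}+\cR.
\]
We have $\partial_SI=I/(2c_p)$ and $\hat c+a_0=c_L+O(g_0^2)$. Hence $r^0_\pm$ satisfies \eqref{req} with the extra term $\nu_2\partial_y^2r^0_\mp$. The correction in $r_\pm$ cancels this term, because
\[
(\partial_t+\lambda_\pm\partial_y)\partial_yr^0_\mp=\pm2\hat c\,\partial_y^2r^0_\mp+\cR.
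\]
For the entropy we have
\[
\vartheta_t=\kappa_p\Bigl(\frac p{p_m}\Bigr)^{1/\gamma}(\log\vartheta)_{yy}+\frac{\kappa_p\vartheta}{c_p\theta}p_{yy}+\cR,\qquad u_{yt}=-p_{yy}+\cR.
\]
Subtracting $\bar\vartheta_t=\kappa_p(\log\bar\vartheta)_{yy}$ gives \eqref{zeq}.
\end{proof}

In the exterior region define the acoustic slope $\varsigma=\sgn(y)\,\partial_yc_L$.

\begin{lemma}\label{lem:slope}
There is a function $\fe\ge0$ such that, in the exterior region,
\begin{gather}
|S_y|+|p_y-\sgn(y)c_Lu_y|+|V_y|^2+|V_{yy}|+|V_{yyy}|\le C\delta|\varsigma|+\fe,\qquad |V_y|\le C|\varsigma|+\fe,\label{simple}\\
\varsigma\le\frac{1+\beta}t+\fe,\qquad\text{and}\qquad |\varsigma|\le\fe\ \text{ if }\ \bigl||\xi|-c_*\bigr|\ge\sqrt\delta.\label{oleinik}
\end{gather}
On the side of a shock one may take $\fe=C(|g_y|+|g_{yy}|+|g_{yyy}|)$, plus exponentially small tails. On the side of a rarefaction, $\|\fe\|+t^{1/4}\|\fe\|_{L^\infty}\lesssim t^{-1+}$.
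\end{lemma}

\begin{proof}
For a shock this follows from \eqref{shock} and $g=o(1)$.

Consider a forward rarefaction. The components $g_-$ and $g_0$ satisfy the second bound in \eqref{sizes} with $r\approx1$. This gives every assertion except the upper bound for $\varsigma$.

Let $\mathsf F'(r)$ be the sound speed on the rarefaction curve, as a function of the forward Riemann invariant. Put $\hat\lambda=\mathsf F'(r_+)$. Then $c_L-\hat\lambda=O(|g_-|+|g_0|+|V_y|)$, and $\varsigma-\hat\lambda_y$ has the size allowed for $\fe$. In this region $\partial_y^kV=O(t^{-(k+1)/2+})$ for $k\ge1$. Hence the derivative of the right side of \eqref{req} is $O(t^{-5/2+})$. It follows that $s=\hat\lambda_y$ satisfies
\[
s_t+(c_L-\partial_y\nu_1)s_y-\nu_1s_{yy}+s^2=O(t^{-9/4+}).
\]
For large $t_0$ the function $(1+\beta)/t$ is a strict supersolution. It exceeds $s$ at $t=t_0$, on $\xi=c_*/8$, and at infinity. The maximum principle completes the proof.
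\end{proof}

The one-sided bound provides a phase that dominates $|\varsigma|$. Let $\mathsf h$ be smooth and odd, with $0\le\mathsf h'\le1$, $\mathsf h'=1$ on $[-\sqrt\delta,\sqrt\delta]$, and $\mathsf h'=0$ outside $[-2\sqrt\delta,2\sqrt\delta]$. Put
\[
\Psi_\pm=3\mathsf h(\xi\mp c_*)\mp\mathbf 1_{\{\pm\xi>0\}}\bigl(1-\chi(\xi/2)\bigr)(c_L-c_*).
\]
Then $|\Psi_\pm|\le C\sqrt\delta$, and $\Psi_\pm$ is constant for $\pm\xi\le c_*/4$. For $\pm\xi\ge c_*/4$, Lemma~\ref{lem:slope} and \eqref{lag} give
\begin{equation}\label{phase}
\begin{gathered}
|\varsigma|-C(\fe+\delta/t)\le\partial_y\Psi_\pm,\qquad |\partial_y\Psi_\pm|\le C(|\varsigma|+1/t),\\
|(\partial_t+\lambda_\pm\partial_y)\Psi_\pm|\le C(\delta|\varsigma|+\fe+\sqrt\delta/t).
\end{gathered}
\end{equation}
For the contact wave we use $\Psi_0=\delta\int_0^{y/\sqrt t}\langle s\rangle^{-11/10}ds$ and $\psi_0=\partial_y\Psi_0$.

\subsection{The flux in a shock layer}

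Consider a forward shock, with speed $\sigma$ and shift $X$. In the variables $\mathbf V=(v,u,c_v\theta+u^2/2)$, write \eqref{lag} as $\mathbf V_t+F(\mathbf V)_y=(B(\mathbf V)\mathbf V_y)_y$, and put $A=F'$. Define
\[
\Phi=F(\mathbf V)-\sigma\mathbf V-B(\mathbf V)\mathbf V_y-\text{const},
\]
with the constant chosen so that $\Phi$ vanishes on the shock profile. Then $(\partial_t+\sigma\partial_y)\mathbf V=-\Phi_y$, and therefore
\begin{equation}\label{flux}
\Phi_t+A\Phi_y=B\Phi_{yy}+B'[\Phi_y]\mathbf V_y.
\end{equation}
Let $\cI=\{|y-\sigma t|\le2\ell\}$ and $\cD_\Phi=\int_\cI(|\Phi_y|^2+|\bar V_y||\Phi|^2)\,dy$.

\begin{lemma}\label{lem:ode}
We have
\[
\|g\|_{H^1(\cI)}\lesssim\|\Phi\|_{H^1(\cI)}+t^{-3/4+},\quad
\|g_y\|_{L^2(\cI)}\lesssim\cD_\Phi^{1/2}+t^{-5/4+},\quad
|X'|\lesssim t^{\epsilon_1}\cD_\Phi^{1/2}+t^{-5}.
\]
\end{lemma}

\begin{proof}
Put $s=y-\sigma t-X$. The first component of $\Phi$ expresses $v$ in terms of $u$ and $\Phi_1$. The other two give $(u,\theta)_y=\mathsf f(u,\theta,\Phi)$ with $\mathsf f$ smooth. For $\Phi=0$ this is the profile equation. Hence $\mathsf y=(u-\bar u,\theta-\bar\theta)$ solves
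\[
\mathsf y_s=(\mathsf M(s)+o(1))\mathsf y+O(\Phi),\qquad \mathsf y_1(0)=0,
\]
where $\mathsf M$ is the linearization along the profile.

The equation $\mathsf y_s=\mathsf M\mathsf y$ is exponentially stable on $s\ge0$. On $s\le0$ it has an exponential dichotomy whose unstable line is spanned by $(\bar u_y,\bar\theta_y)$. Since $\bar u_y(0)\ne0$, the problem with $\mathsf y_1(0)$ prescribed has a Green function bounded by $C_\delta e^{-c_\delta|s-s'|}$. The term $o(1)\mathsf y$ is absorbed in $L^2$, also with a weight $e^{-c'|s|}$ for small $c'>0$. By \eqref{sizes}, $\mathsf y=O(t^{-3/4+})$ and $\mathsf y_s=O(t^{-5/4+})$ at the ends of $\cI$. This proves the first estimate. With Poincar\'e's inequality it also gives
\[
\|e^{-c'|s|}\mathsf y\|_{H^1(\cI)}\lesssim\|e^{-c'|s|}\Phi\|_{L^2(\cI)}+t^{-5}\lesssim\cD_\Phi^{1/2}+t^{-5}.
\]

The derivative $\mathsf y_s$ solves the same type of equation, with source $O(|\Phi_y|+|\bar V_y|(|\mathsf y|+|\Phi|))$ and with $|\mathsf y_s(0)|\lesssim|\mathsf y(0)|+|\Phi(0)|$. This gives the second estimate.

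Finally, $X'=\partial_y\Phi_2/u_y$ at $s=0$. The third estimate follows by interpolation as in \eqref{cheap}.
\end{proof}

\subsection{Characteristic weights and decay}

\begin{proposition}\label{prop:weighted}
Under \eqref{boot}, with the terms involving $\cI$ and $\Phi$ summed over the shocks,
\begin{gather}
\sum_j\|\varrho_jz_j\|_{L^2(\cO)}^2+\|g\|_{H^1(\cI)}^2\lesssim t^{-1+\epsilon_1},\label{w1}\\
\int_{t_0}^ts\Bigl(\cD_\Phi+\int_{|\xi|\le c_*/2}\psi_0(z_-^2+z_+^2)\,dy\Bigr)ds\lesssim t^{\epsilon_1}.\label{w2}
\end{gather}
\end{proposition}

\begin{proof}
Let $\chi_s$ be a cutoff in $(y-\sigma_jt)/\ell$ that equals $1$ within $2\ell$ of a shock, vanishes beyond $3\ell$, and is monotone in between. On the transition set, $\|(z,\Phi)\|\lesssim t^{-1/2+}$, and each derivative gains $t^{-1/2+}$. Thus, in the energies below, a term containing both a derivative of $\chi_s$ and a derivative of $z$ or $\Phi$ is $O(t^{-3/2+})$. The other terms with a derivative of $\chi_s$ are treated in Step~3.

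\step{Step 1: Away from the shocks.}
If wave $j$ is not a shock, put $\phi_j=\varrho_j^2$. If it is a shock, put $\phi_j=|\xi-\lambda_j^\circ|^{3/2}$, where $\lambda^\circ_j$ is the value of $\lambda_j$ at the end state of that shock on the side of $y$. In the region ahead of a shock, multiply all three $\phi_j$ by a constant $M_2$. Define
\[
m_j=\exp\Bigl(-\Lambda\sum_i\sgn(\lambda_j-\lambda_i)\Psi_i\Bigr),\qquad
E_o=t\sum_j\int(1-\chi_s)\phi_jm_jz_j^2\,dy,
\]
where $i\ne j$ runs over the waves that are not shocks.

Outside wave $j$, but within $c_*/2$ of it in $\xi$, the speed $\lambda_j$ differs from its value at the adjacent constant state by $O(t^{-1/2+})$. Farther away it differs by $O(\delta)$. Therefore
\begin{equation}\label{super}
(\partial_t+\lambda_j\partial_y)(t\phi_j)\le
\begin{cases}0,&\text{for a shock},\\ -\frac12t^{-1/10}\phi_j/\varrho_j,&\text{otherwise}.\end{cases}
\end{equation}
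By \eqref{phase}, the factor $m_j$ gives damping at the rate $c\Lambda|\varsigma|$ across a rarefaction of another family. For $j=\pm$ it also gives damping at the rate $c\Lambda\psi_0$. The errors in these rates are $O(\sqrt\delta/t)$.

We now estimate the remaining terms from \eqref{req} and \eqref{zeq}. Note that $\bar r_j$ is locally constant on the support of $\phi_j$.
\begin{enumerate}
\item \emph{The term $\partial_y\lambda_j\,z_j^2$.} In a rarefaction of another family it is absorbed by the damping. For $|y|\le2t^{9/10}$ we have $|\partial_y\lambda_j|\le C\psi_0$, because $\psi_0\gtrsim t^{-0.94}$ there. Where $0<\varrho_j\le t^{-0.15}$, \eqref{super} gives the damping rate $t^{-0.95}/2$, which dominates $|\partial_y\lambda_j|\lesssim t^{-1+}$. Everywhere else $|\partial_y\lambda_j|\lesssim t^{-1.1+}$ by \eqref{sizes}.
\item \emph{The coupling $\bar S_y(z_+-z_-)$.} It is absorbed for large $\Lambda$, since $\fg\le C\psi_0$.
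\item \emph{The coupling $a_0\partial_yr_\mp$.} Within $c_*/2$ of a rarefaction of the family $\mp$, it is $O((|\varsigma|+\fe)|z_0|)+\cR$. There $\phi_0\approx\phi_\pm$, so the damping absorbs the first part. Elsewhere $\partial_yr_\mp=O(t^{-5/4+})$. The coupling is then $O(t^{-1.65+})$ in $L^2(|y|\ge2t^{9/10})$, and its product with $\psi_0^{-1/2}$ is $O(t^{-1.03+})$ in $L^2(|y|\le2t^{9/10})$.
\item \emph{The sources.} By (3) and \eqref{rem}, they have the form $F_1+F_2$, where $\|F_1\|\lesssim t^{-3/2}$, and $F_2$ is central with $\|\psi_0^{-1/2}F_2\|\lesssim t^{-1}$. For $j=0$ the part $F_2$ is Gaussian, hence negligible on the support of $\phi_0$. The sources contribute $C_\delta t^{-1}(1+\sqrt{E_o})$ and a small part of the damping.
\item \emph{The viscous commutators.} They contribute $C\delta t^{-1}E_o+C_\delta t^{-1}\|z\|^2$.
\end{enumerate}
Apart from the terms left to Step~3, we obtain
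\[
E_o'+ct\int_{|\xi|\le c_*/2}\psi_0(z_-^2+z_+^2)\le\frac{\epsilon_1}tE_o+\frac{C_\delta}t.
\]

\step{Step 2: In a shock layer.}
Let $H$ be the Hessian of $-S$ with respect to $\mathbf V$. Then $HA$ is symmetric, and $HB$ is symmetric and nonnegative. There is a constant skew matrix $K_*$ such that $K_*A+HB$ has positive definite symmetric part near $U_*$ \cite{Kawashima}. Put
\begin{gather*}
\mathsf H=\bigl(1-\Lambda(c_L-\sigma)\bigr)H-M_3\frac{y-\sigma t}tH(A-\sigma),\\
E_i=t\int\chi_s\bigl(\Phi\cdot\mathsf H\Phi+\Phi_y\cdot H\Phi_y+\gamma_0\Phi_y\cdot K_*\Phi\bigr)dy.
\end{gather*}
Here $M_3$ depends on $\delta_S$. The second term of $\mathsf H$ is $o(1)$ on the support of $\chi_s$.

The transport term in \eqref{flux} produces $\Phi\cdot\partial_y(\mathsf H(A-\sigma))\Phi$. Split $\Phi$ into its forward characteristic component $\Phi_+$ and the rest $\Phi_*$. By \eqref{shock}, and up to $O(|g_y||\Phi|^2)$, the first term of $\mathsf H$ contributes at most
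\[
|\bar V_y|\bigl(-c|\Phi_+|^2+C|\Phi_+||\Phi_*|+(C-c\Lambda)|\Phi_*|^2+C\Lambda\delta|\Phi|^2\bigr)\le-c|\bar V_y||\Phi|^2.
\]
The second term contributes $-cM_3t^{-1}|(A-\sigma)\Phi|^2+o(1)(|V_y|+t^{-1})|\Phi|^2$. Outside a bounded interval around the center of the shock, $|(A-\sigma)\Phi|\ge c\delta_S|\Phi|$. Inside it, $|\bar V_y|\ge c_\delta$. For large $M_3$, these two negative terms therefore absorb the derivative of the factor $t$.

The viscous terms and the cross term give the dissipation $c(|\Phi_y|^2+|B\Phi_{yy}|^2)$. Here we use that $B'[\cdot]$ takes values in the range of $B$. The commutators $O(|V_y||\Phi||\Phi_y|)$ are absorbed because $|\bar V_y|\le C\delta^2$.

It remains to bound the cubic terms. By Lemma~\ref{lem:ode} and $\|\Phi\|\lesssim t^{-1/2+}$,
\[
\int\chi_s(|g_y|+|\Phi_y|)|\Phi|^2\lesssim(\cD_\Phi^{1/2}+t^{-1+})^{3/2}\,t^{-3/4+}\le o(1)\cD_\Phi+t^{-2}.
\]
Hence $E_i'+ct\cD_\Phi\le C_\delta/t$, apart from the terms left to Step~3.

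\step{Step 3: Matching.}
On the transition set, $\Phi=\sum_j(\lambda_j-\sigma)z_j\mathbf r_j+O_{L^2}(t^{-1+})$. Here the $\mathbf r_j$ are $H$-orthogonal eigenvectors of $A$ at the adjacent constant state, and $n_j=\mathbf r_j\cdot\mathsf H\mathbf r_j\approx1$. The remaining terms in $(E_o+M_1E_i)'$ are, up to $O(t^{-3/2+})$,
\[
t\int\partial_y\chi_s\sum_j(\lambda_j-\sigma)\bigl[M_1n_j(\lambda_j-\sigma)^2-\phi_jm_j+o(1)\bigr]z_j^2\,dy.
\]
Behind the shock, $\partial_y\chi_s\ge0$. For $j\ne+$ we have $\lambda_j-\sigma\le-c$, and we fix $M_1$ so that the bracket is positive. For $j=+$ we have $\lambda_+>\sigma$, and the bracket is negative because $M_1\delta_S^2\ll\delta_S^{3/2}$.

Ahead of the shock, $\partial_y\chi_s\le0$ and all $\lambda_j<\sigma$. We fix $M_2$ so that all three brackets are negative.

The integral is therefore nonpositive. The initial energy is bounded independently of $t_0$. Gronwall's inequality and Lemma~\ref{lem:ode} now give \eqref{w1} and \eqref{w2}.
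\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:planar}]
It remains to estimate each component on its own wave. For a forward rarefaction put $z=\mathbf 1_{\{\xi>0\}}(1-\chi)z_+$. For the contact wave put $z=\chi z_0$. By Lemma~\ref{lem:normal} these functions satisfy, respectively,
\[
z_t+\bigl(\mathsf F(\bar r_++z)-\mathsf F(\bar r_+)\bigr)_y-(\nu_1z_y)_y=F,\qquad z_t-(\nu_0z)_{yy}=F.
\]
In both cases $\|F\|_{L^1}\lesssim t^{-1+\epsilon_1}$. Indeed, $\cR$ and the residual of $\bar r_+$ are $O(t^{-1})$ in $L^1$. The cutoff terms and $(c_L-\hat\lambda)\partial_yr_+$ are bounded by \eqref{w1}, the Cauchy--Schwarz inequality and $\|\partial_yr_+\|\lesssim t^{-1/2}$. The other terms are smaller, by \eqref{sizes}.

Kato's inequality gives $\|z\|_{L^1}\lesssim t^{\epsilon_1}$. Since $|\partial_y\bar r_+|+|\partial_y\nu_0|^2\le C/t$, we also have
\[
\frac d{dt}\|z\|^2+c\|z_y\|^2\le\frac Ct\|z\|^2+2\|F\|_{L^1}\|z\|_{L^\infty}.
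\]
Now use $\|z\|^2\le\|z\|_{L^1}\|z\|_{L^\infty}$ and $\|z\|_{L^\infty}\le C\|z\|_{L^1}^{1/3}\|z_y\|^{2/3}$. We get $(t\|z\|^2)'\lesssim t^{-1/2+2\epsilon_1}$. Together with \eqref{w1} and \eqref{tower}, this gives
\[
\|g\|\lesssim t^{-1/4+\epsilon_1},\qquad
\sum_j\|\varrho_jg_j\|+\|g\|_{L^\infty(\cI)}\lesssim t^{-1/2+\epsilon_1},\qquad
\|g\|_{L^\infty(\cO)}^2\lesssim t^{-1/4+4\epsilon_1}\ell^{-3/4}.
\]
Lemma~\ref{lem:ode} and \eqref{w2} give $|X_j|\lesssim t^{2\epsilon_1}$. Recall that $\ell=t^{1-100\epsilon_1}$. With Lemma~\ref{lem:deriv}, every inequality in \eqref{boot} is thus strictly improved when $t_0$ is large.
\end{proof}

\section{Three-dimensional weighted energy estimates}\label{sec:adjoint}

From now on $(\rho,u,\theta,p)$ denote the planar solution in Eulerian coordinates, with $u$ scalar. A prime denotes $\partial_1$, and functions of $y$ are evaluated at $Y(t,x_1)$. We put
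\[
D=-\partial_t-u\partial_1,\qquad q=c_p\theta,\qquad c_E=c_L/\rho=\sqrt{(\gamma-1)q}.
\]
Thus $DY=0$, and $-\frac d{dt}\int J=\int(DJ-u'J)$ for any density $J$.

\subsection{Planar coefficient estimates}

Define
\[
\fs=\sum_{i=1}^3|\partial_1^iU_b|,\qquad \fr=|u'|+|p'|+|U_b'|^2+|U_b''|+|U_b'''|,\qquad \fa=|p'|+|(u-\bar u^0)'|.
\]
The planar equations give $|DU_b|\le C\fr$ and $\rho Du=p'-\nu u''$.

\begin{proposition}\label{prop:coef}
In the central region,
\begin{gather*}
|u|+\sum_{i=1}^5|\partial_1^iU_b|\le C\delta t^{-1/2},\qquad \fr\le C\delta/t,\qquad |u-\bar u^0|\lesssim t^{-3/4+},\\
\fa\lesssim t^{-5/4+},\qquad |u''|+|D(u')|\lesssim t^{-3/2+},\qquad |(U_b-\bar U)'|\lesssim t^{-1+}.
\end{gather*}
The last bound improves to $t^{-1.1}$ for $|y|\ge2t^{9/10}$. Moreover,
\begin{equation}\label{budgets}
\int_{t_0}^\infty t^{3/10}\|\fa\|_{L^\infty(|y|\le t^{3/4})}dt<\infty,\qquad
\int_{t_0}^\infty\|\fe\|^{4/3}dt<\infty,\qquad \|\fe\|\lesssim t^{-1/2+}.
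\end{equation}
\end{proposition}

\begin{proof}
The pointwise bounds follow from \eqref{contact} and \eqref{sizes}.

For $|y|\le t^{3/4}$ we have $\psi_0\gtrsim t^{-0.775}$. Hence \eqref{w2} gives $\int_T^{2T}\|g_\pm\|_{L^2(|y|\le t^{3/4})}dt\lesssim T^{0.39}$. By \eqref{bern}, the corresponding integral of $\|\fa\|_{L^\infty}$ is $O(T^{-0.36+})$. This proves the first part of \eqref{budgets}.

Lemmas~\ref{lem:slope} and~\ref{lem:ode}, together with \eqref{cheap}, give $\|\fe\|^2\lesssim t^{0+}\cD_\Phi+t^{-2+}$. By \eqref{w2}, $\int_T^{2T}\|\fe\|^2dt\lesssim T^{-1+}$, and H\"older's inequality gives the second part. The third follows from \eqref{w1} and \eqref{cheap}.
\end{proof}

\subsection{The adjoint system}

For $h=(h_\rho,h_m,h_E)$, define as in \cite{DHLX}
\begin{gather*}
e=\nabla h_E,\qquad G=\nabla h_m+u\,\bn\otimes e,\qquad b=\nabla h_\rho+u\nabla h_{m1}+\tfrac12u^2e,\\
a=b+qe,\qquad d=\operatorname{tr}G,\qquad \Omega=\curl(h_m+uh_E\bn),\qquad P=(a,b,d,e).
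\end{gather*}
Here $(\nabla h_m)_{il}=\partial_lh_{mi}$, and $e_1$ is the first component of $e$. We write $G_{1\cdot}$ and $G_{\cdot1}$ for the first row and column of $G$. With $\tau_b=\tau[\nabla(u\bn)]$, put
\[
Q_\rho=-\frac{\kappa\theta}\rho\Div e,\qquad Q_m=a+\frac1\rho\bigl(\Div\tau[G]-\tau_be\bigr),\qquad Q_E=(\gamma-1)d+\frac\kappa{\rho c_v}\Div e.
\]
The adjoint system with source $\phi=(\phi_\rho,\phi_m,\phi_E)$ is
\begin{equation}\label{adj}
Dh=\bigl(Q_\rho-uQ_{m1}+\tfrac12u^2Q_E,\ \ Q_m-uQ_E\bn,\ \ Q_E\bigr)+\phi.
\end{equation}
With $\mathbf z=\mathbf U_b/\rho$ we have $\mathbf z\cdot Dh=R\theta d+\mathbf z\cdot\phi$. Thus \eqref{adj} is a transport equation for $\mathbf z\cdot h$, coupled to parabolic equations for $h_m+uh_E\bn$ and $h_E$. It has the structure of the linearized system with time reversed, and it is well posed backward in Sobolev spaces \cite{Kawashima}.

\begin{lemma}\label{lem:dual}
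Let $U=U_b+Z$ solve \eqref{NSF}, let $f=\mathbf U-\mathbf U_b$, and let $h$ solve \eqref{adj}. Then
\begin{equation}\label{dual}
\frac d{dt}\langle f,h\rangle=-\langle f,\phi\rangle+\int_{\R^3}\bigl(N_1:G+N_2\cdot e+N_3\cdot\Div\tau[G]+N_4\Div e\bigr)dx,
\end{equation}
where, with $\hat\rho=\rho+Z_\rho$,
\begin{gather*}
N_1=\hat\rho\Bigl(Z_u\otimes Z_u-\frac{\gamma-1}2|Z_u|^2I\Bigr),\qquad N_3=-\frac{Z_\rho Z_u}\rho,\qquad
N_4=-\frac\kappa\rho\Bigl(Z_\rho Z_\theta+\frac{\hat\rho|Z_u|^2}{2c_v}\Bigr),\\
N_2=\hat\rho\Bigl(c_pZ_\theta+\frac{|Z_u|^2}2\Bigr)Z_u+\Bigl(\frac{Z_\rho}\rho\tau_b-\tau[\nabla Z_u]\Bigr)Z_u.
\end{gather*}
\end{lemma}

\begin{proof}
Let $Z_p$ be the pressure difference. The difference of the Euler fluxes, paired with $\nabla h$, is
\[
uf\cdot\partial_1h+\hat\rho Z_u\cdot\bigl(a+(c_pZ_\theta+|Z_u|^2/2)e\bigr)+\hat\rho Z_u\otimes Z_u:G+Z_pd.
\]
After integration by parts, the viscous fluxes contribute
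\[
Z_u\cdot\Div\tau[G]-Z_u\cdot(\tau_b+\tau[\nabla Z_u])e+\kappa Z_\theta\Div e.
\]
Finally, $f\cdot(Dh-\phi)=Z_\rho Q_\rho+\hat\rho Z_u\cdot Q_m+\bigl(Z_p/(\gamma-1)+\hat\rho|Z_u|^2/2\bigr)Q_E$. Combining these three identities gives \eqref{dual}.
\end{proof}

For the rest of this section we take the Fourier transform in $x_\perp$. We fix $\zeta\in\R^2\setminus\{0\}$ and put $k=|\zeta|$ and $\nabla=(\partial_1,i\zeta)$. Integrals and norms are in $x_1$. A product of two unknowns means the real part of their Hermitian product. All constants are independent of $\zeta$.

Until Proposition~\ref{prop:adjoint} we take $\phi=0$. Differentiating \eqref{adj} gives
\begin{equation}\label{grad}
\begin{aligned}
Db&=\nabla Q_\rho+(Du)G_{1\cdot}+u'(b_1-Q_{m1})\bn,\\
De&=\nabla Q_E+u'e_1\bn,\qquad Da=Db+qDe+(Dq)e,\\
DG&=\nabla Q_m+(Du)\,\bn\otimes e+u'(G_{\cdot1}-Q_E\bn)\otimes\bn,\\
Dd&=\Div Q_m+(Du)e_1+u'(G_{11}-Q_E),\\
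D\Omega&=\curl Q_m+(Du)\,e\times\bn+u'\,\bn\times G_{\cdot1}.
\end{aligned}
\end{equation}
The definitions also give, with a constant matrix $\mathsf C$,
\begin{equation}\label{compat}
\begin{gathered}
\curl b=u'\bn\times G_{1\cdot},\qquad \curl a=\curl b+q'\bn\times e,\qquad \sum_i\partial_iG_{i\cdot}=\nabla d+u'e_\perp,\\
Q_m=a+\rho^{-1}\bigl(\nu\nabla d-\mu\curl\Omega+u'\mathsf Ce\bigr).
\end{gathered}
\end{equation}
The principal inviscid part is thus the acoustic system $Da=c_E^2\nabla d$, $Dd=\Div a$.

\subsection{The spatial weights and coercivity}

For a large constant $M$, define the vorticity weight by
\[
w_0=t^{-1/2}\Bigl(t^{-\beta}+\frac1{1+kt}\Bigr),\qquad
\frac1w=1+\frac1{w_0}\Bigl\langle\frac y{M\sqrt t}\Bigr\rangle^{-1-4\beta}.
\]
Then $w_0/2\le w\le w_0\langle y/\sqrt t\rangle^{1+4\beta}$, and $w=1-O(t^{-\beta})$ for $|\xi|\ge c_*/16$. Moreover,
\begin{equation}\label{wder}
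\frac{|w'|}w\le\frac C{M\sqrt t},\qquad \frac{Dw}w\le(1-w)\Bigl(\frac{1+3\beta}t+m_k\Bigr),\qquad \int_{t_0}^Tm_k\,dt\le\log(1+T^\beta).
\end{equation}
Here $m_k$ is the positive part of $-\partial_t\log\bigl(1+t^\beta/(1+kt)\bigr)$. The last bound holds because $t^\beta/(1+kt)$ has a single maximum.

For the entropy put
\[
\varkappa=\frac{\kappa_p}\rho,\quad \tilde h=h_\rho+\varkappa d,\quad W=t^{1/2-\beta},\quad \widetilde W=\frac W{1+k^2W},\quad \mathcal B=\tfrac12\widetilde Wk^2\|\chi\tilde h\|^2.
\]
Note that $W/t\le w_0$ and $\widetilde Wk^2\le1$. To recover the missing dissipation we use
\begin{equation}\label{pi}
\pi=\mathbf z\cdot\Delta h+2\mathbf z'\cdot\partial_1h=\Div(a-R\theta e)+u'G_{11}+c_v\theta'e_1.
\end{equation}
Let $\varsigma^-=\max\{-\varsigma,0\}$, and write $\int_\ext$ for the integral over the exterior region. The norms we shall control are
\begin{align*}
\cE_0&=\|P\|^2+\int w|\Omega|^2,\qquad \cE_*=\cE_0+\|\pi\|^2+\mathcal B,\qquad \cD_0=\|\nabla P\|^2+\|\pi\|^2+\int w|\nabla\Omega|^2,\\
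\cD&=\cD_0+t^{-\beta}\int\fg(|a|^2+d^2)+\int_\ext\varsigma^-|\nabla h|^2+\widetilde Wk^2\|\chi\nabla\tilde h\|^2,\qquad \cG=\cD+\frac{\cE_*}t.
\end{align*}
Since $|\nabla F|\ge k|F|$, we have $\cD\ge\min\{1,k^2\}\cE_*$.

We call a quantity \emph{admissible}, and denote it by $\Err$, if it is bounded by
\[
(C\sqrt\delta+o(1))\cG+m(t)\cE_*
\]
for some $m\in L^1(t_0,\infty)$ independent of $\zeta$.

\begin{lemma}\label{lem:coercive}
We have
\begin{equation}\label{divcurl}
w_0\|G\|^2+t^{-1/4-\beta}\int_{|y|\ge t^{3/4}}|G|^2+\int_\ext|G|^2\le C\cE_0.
\end{equation}
The same bound holds for $\nabla G$, with right side $C\cD_0+(C\delta+o(1))\cG$. Also
\begin{equation}\label{bperp}
t^{-\beta}\int\fg|b_\perp|^2\le C\delta\cG.
\end{equation}
Let $P_0=|P|+\sqrt w|\Omega|$ and $P_1=|\nabla P|+|\pi|+\sqrt w|\nabla\Omega|$. The integrals over the central region of
\begin{equation}\label{admc}
\begin{gathered}
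\frac\delta tP_0^2,\qquad \frac\delta{\sqrt t}P_1(P_0+P_1+|\nabla G|),\qquad t^{-9/10}(P_0|\nabla G|+P_1|G|),\\
(\fa+t^{-7/5})P_0|G|,\qquad t^{-8/5}|G|^2,\qquad t^{-3/2}|G||\nabla G|
\end{gathered}
\end{equation}
are admissible. So are the integrals over the exterior region of
\begin{equation}\label{adme}
\bigl(\fe+\sqrt\delta/t+(\delta+t^{-\beta})\fs+|U_b''|+|U_b'''|\bigr)|\nabla h|^2,\qquad (\fs+t^{-1})(|\nabla h|+|\nabla^2h|)|\nabla^2h|.
\end{equation}
\end{lemma}

\begin{proof}
The matrix $\nabla h_m$ is obtained from $\Div h_m=d-ue_1$ and $\curl h_m=\Omega-ue\times\bn$ by operators $\partial_i\partial_j\Delta^{-1}$. These are bounded on $L^2(\R)$. Off the diagonal their kernels are $O(ke^{-k|x_1-x_1'|})$. Splitting $\Omega$ at $|y|=r/2$ gives
\[
\int_{|y|\ge r}|G|^2\le C\Bigl(\sup_{|y|\ge r/2}\frac1w+ke^{-ckr}\int_{|y|\le r/2}\frac1w\Bigr)\cE_0.
\]
The last integral is at most $C(r+t\min\{t^\beta,1+kt\})$. Taking $r=0$, $r=t^{3/4}$ and $r=c_*t/8$ proves \eqref{divcurl}.

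The same argument applies to $\nabla G$, with right side $C(\cD_0+\|u'e\|^2)$. In the exterior region, Lemma~\ref{lem:slope} gives $\fs\le C(\varsigma^-+t^{-1}+\fe)$. Since $\|\fe P\|^2\le2\|\fe\|^2\|P\|\|\nabla P\|$, we obtain $\|\fs P\|^2\le(C\delta+o(1))\cG$. This proves the assertion about $\nabla G$.

For \eqref{bperp}, write $b_\perp=i\zeta(\tilde h-\varkappa d)+O(|u||\nabla h|)$. We have $t^{-\beta}\fg\le C\delta W/t$, and $\fg$ is exponentially small where $\chi\ne1$. Since $W=\widetilde W(1+k^2W)$ and $W\le t$,
\[
\frac Wtk^2\|\chi\tilde h\|^2\le\frac{2\mathcal B}t+\widetilde Wk^4\|\chi\tilde h\|^2\le C\cG.
\]
The other parts of $b_\perp$ contribute $Ck^2\|d\|^2+CWt^{-2}w_0^{-1}\cE_0\le C\cG$.

In \eqref{admc}, a factor $G$ or $\nabla G$ costs at most $t^{1/4+\beta/2}$, and $(\cE_*\cG)^{1/2}\le t^{1/2}\cG$. This handles all terms except $\fa P_0|G|$. For $|y|\le t^{3/4}$ that term is covered by \eqref{budgets}. For $|y|\ge t^{3/4}$ it is at most $C_\delta t^{-5/4+}t^{1/8+\beta/2}\cE_0$, by \eqref{divcurl}.

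For \eqref{adme} we use \eqref{simple}, the bound for $\fs$ above, $\fs\le C\delta$, and
\[
\int_\ext\fe|\nabla h|^2\le C\|\fe\|\,\cE_0^{3/4}\cG^{1/4}\le\delta\cG+C_\delta\|\fe\|^{4/3}\cE_0.\qedhere
\]
\end{proof}

\subsection{The acoustic and vorticity energy}

For a small $\gamma_2>0$, put
\[
J=\frac12\Bigl(\frac{|a|^2}{c_E^2}+\frac{|b|^2}q+d^2+w|\Omega|^2\Bigr)+\frac{\gamma_2}2(1-\chi)\Bigl(\frac{|a|^2}{c_E^2}+\frac{|b|^2}q+|G|^2\Bigr).
\]
Let $\omega$ be the constant multiple of $e^{\Lambda_1(\Psi_--\Psi_+)}$ that equals $1$ for $|\xi|\le c_*/4$. Then $\omega=1+O(\sqrt\delta)$. We also need the correction
\[
\mathcal C=\int\frac{a\cdot F_c}{c_E^2},\qquad F_c=-\mu(\bar v^0)'\,\Omega\times\bn+\bar u^0G_{\cdot1}.
\]
By \eqref{divcurl}, $\mathcal C=o(1)\cE_0$.

\begin{lemma}\label{lem:main}
If $M$ is large in terms of $\beta$, and $\Lambda_1$ is large in terms of $\beta$ and $\gamma_2$, then
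\begin{multline*}
-\frac d{dt}\Bigl(\int\omega J+\mathcal C\Bigr)+c\Bigl(\|\nabla d\|^2+\|\nabla e\|^2+\int w|\nabla\Omega|^2\Bigr)+c\gamma_2\int_\ext\varsigma^-|\nabla h|^2\\
\le\Bigl(\frac{1+4\beta}t+m_k\Bigr)\int\omega J+C\gamma_2\Bigl(\cD_0+\frac{\cE_0}t\Bigr)+\Err.
\end{multline*}
The displayed constants $c,C$ do not depend on $\gamma_2$ or $\Lambda_1$.
\end{lemma}

\begin{proof}
\textit{Step 1: Dissipation and flux.}
The principal heat conduction terms in $Da$ and $Db$ are $-(\gamma-1)\nabla Q_\rho$ and $\nabla Q_\rho$. Since $c_E^2=(\gamma-1)q$ and $a-b=qe$, they contribute $-\int\omega e\cdot\nabla Q_\rho$. Using \eqref{compat} and $\Div\Omega=0$, we find that the first part of $J$ yields the dissipation
\[
\int\omega\Bigl(\frac{\kappa\theta}\rho|\Div e|^2+\frac\nu\rho|\nabla d|^2+\frac\mu\rho w|\nabla\Omega|^2\Bigr).
\]
Here $\|\Div e\|=\|\nabla e\|$. By \eqref{wder}, the commutator with $w$ costs half of the last term and $CM^{-2}t^{-1}\int\omega J$. We fix $M$ so that $CM^{-2}\le\beta/2$. The other viscous commutators are admissible, except for $-\mu d(1/\rho)'(\curl\Omega)_1$ in the central region.

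By \eqref{compat}, the principal inviscid terms form a divergence, with normal flux
\[
J_1=a_1d+\gamma_2(1-\chi)\,a\cdot G_{1\cdot}.
\]
In the second part of $J$ we integrate the viscous terms by parts once. By Lemma~\ref{lem:coercive}, these terms and those with a derivative of $\chi$ are bounded by $C\gamma_2(\cD_0+\cE_0/t)+\Err$.

\step{Step 2: The region $|\xi|\le c_*/4$.}
Here $\omega=1$ and $|Du|\le C\fa+t^{-7/5}$. Where $\chi\ne1$ we also have $\fs\le C\fe$. By \eqref{grad}, Proposition~\ref{prop:coef} and Lemma~\ref{lem:coercive}, all remaining terms are admissible except possibly
\begin{gather*}
T_1=d\bigl[-\mu(\bar v^0)'(\curl\Omega)_1+(\bar u^0)'G_{11}\bigr],\qquad T_2=wq'\,\Omega\cdot(\bn\times e),\\
T_3=O\bigl(w|(\bar u^0)'||G||\Omega|\bigr),\qquad T_4=\tfrac12(Dw)|\Omega|^2.
\end{gather*}
The term $T_4$ is bounded by \eqref{wder}. The term $T_3$ is admissible, because \eqref{contact} gives $\sqrt w|(\bar u^0)'|\le C\delta\sqrt{w_0}/t$.

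By \eqref{compat}, $T_1=d\Div F_c-\bar u^0d\,\partial_1d$, and the second part is admissible. The first part cancels the contribution $\int\nabla d\cdot F_c$ of $Da=c_E^2\nabla d+\cdots$ to $-d\mathcal C/dt$. We check the other terms of $d\mathcal C/dt$. Write $F_c=\mathsf KG$. Then
\[
|\mathsf K|+t^{1/2}|\mathsf K'|+t|D\mathsf K|\le C\delta t^{-1/2}e^{-cy^2/t}.
\]
After one integration by parts, the terms containing $\nabla Q_m$ and $\nabla\Div e$ are bounded by
\[
C\delta\bigl(t^{-1/2}|\nabla a|+t^{-1}|a|\bigr)(|P|+|\nabla G|)+C\delta|\nabla e|\bigl(t^{-1/2}|\nabla G|+t^{-1}|G|\bigr).
\]
The remaining terms are $O(t^{-3/2}(|P|+|\nabla P|+|\nabla G|)|\nabla h|+t^{-7/4+}|G|^2)$. All of these are admissible.

In $T_2$ we split $q'$ into its profile part, which is $O(\fg)$, and a remainder. For $|y|\le2t^{9/10}$ we have $\sqrt w\le Ct^{-0.04}$. Hence, by Proposition~\ref{prop:coef}, $\sqrt w$ times the remainder is $O(t^{-1.03})$ throughout the region. For the profile part, the Cauchy--Schwarz inequality and \eqref{contact} give
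\[
\int w\fg|e_\perp||\Omega|\le C\Bigl[\Bigl(t^{-\beta}+\frac1{1+kt}\Bigr)\int\fg|e_\perp|^2\Bigr]^{1/2}\Bigl[\frac{\delta\cE_0}t\Bigr]^{1/2}.
\]
By \eqref{bperp} and the definition of $\cD$, we have $t^{-\beta}\int\fg|e_\perp|^2\le C\cG$. Since $\partial_1e_\perp=i\zeta e_1$, we also have $\|e_\perp\|_{L^\infty}^2\le2k\|e\|^2$. Thus the first bracket is at most $C\cG$, and $T_2$ is admissible.

\step{Step 3: The region $\xi\ge c_*/4$.}
Here $\chi=0$ and $w=1-o(1)$, so $J\ge c\gamma_2|\nabla h|^2$. Also $Dw\le o(1)/t+m_kw$. By \eqref{phase}, the derivatives of $\omega$ contribute $\omega'(c_EJ-J_1)$ up to admissible terms. We have
\begin{multline*}
\frac2{c_E}(c_EJ-J_1)=\Bigl|\frac{a_1}{c_E}-d\Bigr|^2+\frac{|a_\perp|^2}{c_E^2}+\frac{|b|^2}q+w|\Omega|^2\\
+\gamma_2\Bigl(\Bigl|\frac a{c_E}-G_{1\cdot}\Bigr|^2+\frac{|b|^2}q+|G_{2\cdot}|^2+|G_{3\cdot}|^2\Bigr)=:\mathcal F^2.
\end{multline*}
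The contribution is therefore at most $-c\Lambda_1|\varsigma|\mathcal F^2$, up to admissible terms. The form $\mathcal F^2$ vanishes exactly on the line
\begin{equation}\label{line}
b=0,\qquad a=c_Es\,\bn,\qquad G=s\,\bn\otimes\bn.
\end{equation}

The remaining part of $DJ-u'J$ is a quadratic form in $\nabla h$, with coefficients linear in $(U_b',DU_b)$. By \eqref{simple} and \eqref{adme}, we may replace these coefficients by their values for a forward simple wave:
\[
p'=\rho c_Eu',\qquad c_E'=\tfrac{\gamma-1}2u',\qquad DU_b=c_EU_b',\qquad u'+c_E'=\varsigma.
\]
On the line \eqref{line}, the undifferentiated terms in \eqref{grad} are then $c_Es(u'+2c_E')$ for $Da_1$, and $u's$ for $Dd$ and $DG_{11}$. The corrections from \eqref{compat} vanish there. Adding the derivative of $c_E^{-2}$ and the term $-u'J$, we find that the form equals
\[
(1+\gamma_2)s^2\bigl[(u'+2c_E')+u'-c_E'-u'\bigr]=\varsigma J
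\]
on the line. In general it is therefore at most $\varsigma J+C(\gamma_2)|\varsigma||\nabla h|\mathcal F$.

For large $\Lambda_1$, the two contributions together are at most $(\varsigma+\beta|\varsigma|)J$. By \eqref{oleinik},
\[
\varsigma+\beta|\varsigma|\le\frac{1+3\beta}t+2\fe-\frac12\varsigma^-.
\]
The region $\xi\le-c_*/4$ is symmetric. The growth terms of size $1/t$ from Steps~2 and~3 act on disjoint regions, so they do not add. This proves the lemma.
\end{proof}

\subsection{The Morawetz, entropy and density estimates}

Define
\[
\mathcal M=-\sgn(S^m_+-S^m_-)\,t^{-\beta}\int q^{-3/2}a_1d,\qquad
\mathcal K=\int\Bigl(\frac{\nu^2}{2p^2}\pi^2-\frac\nu p\pi d\Bigr).
\]
The functional $\mathcal K$ is an adjoint version of Kanel's density estimate \cite{Kanel}.

\begin{lemma}\label{lem:aux}
We have
\begin{align}
-\frac{d\mathcal M}{dt}+ct^{-\beta}\int\fg(|a|^2+d^2)&\le\Err,\label{mor}\\
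-\frac{d\mathcal B}{dt}+c\widetilde Wk^2\|\chi\nabla\tilde h\|^2&\le C\|\nabla d\|^2+\Err,\label{ent}\\
-\frac{d\mathcal K}{dt}+c(\|\pi\|^2+\|\nabla P\|^2)&\le C(\|\nabla d\|^2+\|\nabla e\|^2)+\Err.\label{kan}
\end{align}
\end{lemma}

\begin{proof}
\textit{Step 1: The Morawetz estimate.}
By \eqref{compat}, $\partial_1a_\perp-\nabla_\perp a_1=(q'/q)(a_\perp-b_\perp)+u'G_{1\perp}$. Integration by parts gives
\begin{multline*}
\int q^{-3/2}\bigl(c_E^2d\,\partial_1d+a_1\Div a\bigr)\\
=\int q^{-5/2}q'\Bigl(\frac{c_E^2d^2}4+\frac{3a_1^2}4+\frac{|a_\perp|^2}4-a_\perp\cdot b_\perp\Bigr)+\int q^{-3/2}u'a_\perp\cdot G_{1\perp}.
\end{multline*}
The profile part of $q'$ has the sign of $S^m_+-S^m_-$ and size comparable to $\fg$. With \eqref{bperp}, it gives the dissipation in \eqref{mor}. In the central region, the remainder of $q'$ contributes $t^{-\beta}t^{-1+}\cE_0$. This is admissible because $\epsilon\ll\beta$.

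The terms that contain a profile derivative together with $G$ or $\nabla\Omega$ are bounded by
\[
Ct^{-\beta}\int|a|\bigl(\fg|\nabla\Omega|+|(\bar u^0)'||G|\bigr)
\le C\cD^{1/2}\Bigl[\delta t^{-1/2-\beta}\Bigl(\|\nabla\Omega\|^2+\frac{\|G\|^2}t\Bigr)\Bigr]^{1/2}\le C\sqrt\delta\,\cG.
\]
The other viscous terms are integrated by parts once. They and all remaining terms are bounded by $Ct^{-\beta}\|\nabla P\|^2$ and by the quantities in \eqref{admc} and \eqref{adme}.

\step{Step 2: The entropy estimate.}
We have $Q_\rho=\varkappa(\Div b-\Div a+q'e_1)$. The term $\Div a$ cancels in $D\tilde h$. Also $b=\nabla\tilde h-\nabla(\varkappa d)+uG_{1\cdot}-u^2e/2$. Therefore, on the support of $\chi$,
\[
D\tilde h=\varkappa\Delta\tilde h+O(\delta t^{-1/2})\nabla\tilde h+\varkappa\Div F_1+F_2,
\]
where $|F_1|\le C(|\nabla d|+\fs|P|)$ and
\[
|F_2|\le C(\fg+t^{-3/4+})|a|+C\delta t^{-1/2}(|\nabla P|+|\nabla G|)+C\delta t^{-1}|\nabla h|.
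\]
Multiply by $\widetilde Wk^2\chi^2\tilde h$. The derivatives $D\widetilde W$ and $D\chi$ are nonpositive. The term with $|\chi'|^2$ is $O(Wt^{-2})\cE_0$, which is admissible.

Since $\widetilde Wk^2\le1$, the term $F_1$ costs $C\|\chi F_1\|^2$. Since $k|\tilde h|\le|\nabla\tilde h|$, the term $F_2$ costs $CW\|\chi F_2\|^2$. The latter is admissible because
\[
W\fg^2\le C\delta t^{-\beta}\fg,\qquad Wt^{-3/2+}\in L^1(t_0,\infty),\qquad W/t\le w_0.
\]
This proves \eqref{ent}.

\step{Step 3: The density estimate.}
From $\mathbf z\cdot Dh=R\theta d$ we get
\begin{multline*}
D\pi=\Delta(R\theta d)-u''Q_{m1}-(c_v\theta''+u'^2)Q_E+\mathbf z\cdot(2u'\partial_1^2h+u''\partial_1h)\\
+D\mathbf z\cdot\Delta h+2\bigl(u'\mathbf z'+D(\mathbf z')\bigr)\cdot\partial_1h.
\end{multline*}
Put $\mathsf L=\Div(\nu\nabla d/\rho)$. Using \eqref{pi} and \eqref{grad}, we obtain
\[
D(\nu\pi/p)=\mathsf L+F_3,\qquad Dd=\mathsf L+\pi+R\theta\Div e+F_4,
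\]
where
\begin{align*}
|F_3|&\le C\bigl[\fs|\nabla d|+\fr(P_1+|\nabla G|)+(\fs^2+|U_b''|+|U_b'''|)|P|+(|D(u')|+u'^2)|G|\bigr],\\
|F_4|&\le C\bigl[\fs(|P|+|\nabla P|+|\nabla G|)+|u'||G|\bigr].
\end{align*}
In $-d\mathcal K/dt$ the products of $\pi$ with $\mathsf L$ cancel. What remains is
\[
\int\Bigl(-\frac\nu p\pi^2+\frac\nu\rho|\nabla d|^2-\frac\nu\rho\pi\Div e\Bigr)+\int O\bigl(|\pi||F_3-F_4|+|d||F_3|+|u'||\pi|(|\pi|+|d|)\bigr).
\]
The second integral is admissible. Finally, \eqref{pi} and \eqref{compat} express the divergence and curl of $a$ and $b$. Hence $\|\nabla P\|^2\le C(\|\pi\|^2+\|\nabla d\|^2+\|\nabla e\|^2)+\Err$, and \eqref{kan} follows.
\end{proof}

\subsection{The combined energy inequality}

For $s\ge t_0$ put
\[
[h]_s^2=\sup_{s\le t\le2s}\cE_*(t)+\int_s^{2s}\cG\,dt,\qquad
\|\phi\|_*^2=\sum_{i\le2}\|\nabla^i\phi\|^2+t^{1/2}\|\chi\phi_\rho\|^2.
\]

\begin{proposition}\label{prop:adjoint}
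Let $T\ge16t_0$. Let $\phi$ be supported in $T\le t\le2T$, and let $h$ solve \eqref{adj} with $h=0$ for $t\ge2T$. Put $\Theta=(\int\|\phi\|_*^2dt)^{1/2}$ and $\hat k=\min\{1,k\}$. Then, for $t_0\le s\le T$,
\begin{align}
[h]_s&\le C_0T^{n_0\beta}(T/s)^{1/2}e^{-c\hat k^2(T-2s)_+}\,\Theta,\label{adj1}\\
\|h(t_0)\|_{L^\infty(\R)}&\le C_0T^{n_0\beta}\bigl(T^{1/2}+k^{-1/2}\bigr)e^{-c\hat k^2T}\,\Theta.\label{adj2}
\end{align}
\end{proposition}

\begin{proof}
Define
\[
\cE=\int\omega J+\mathcal C+\mathcal M+\gamma_1\mathcal K+\gamma_2\mathcal B.
\]
After $M$, we fix $\gamma_1\ll\beta$, then $\gamma_2\ll\gamma_1$, and then $\Lambda_1$. Since $\mathcal K\ge-\|d\|^2/2$ and $\mathcal C,\mathcal M=o(1)\cE_0$, we have $\cE\approx\cE_*$ and $\int\omega J\le(1+\beta)\cE$.

At each time, $\cE$ is a quadratic form in $h$. The source therefore adds $2\cE[h,\phi]$ to $-d\cE/dt$. In each part of this bilinear form that contains $P$, $G$ or $\tilde h$, we move one derivative from $\phi$ to $h$. Lemma~\ref{lem:coercive}, together with $\widetilde W\le t^{1/2}$ and $\widetilde Wk^2\le1$, gives $|\cE[h,\phi]|\le C\cG^{1/2}\|\phi\|_*$.

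Now add the inequalities of Lemmas~\ref{lem:main} and~\ref{lem:aux}. For small $\delta$ and large $t_0$ we get
\[
-\frac{d\cE}{dt}+c\cD+c\hat k^2\cE\le\Bigl(\frac{1+8\beta}t+2m_k+m\Bigr)\cE+C\|\phi\|_*^2,\qquad m\in L^1(t_0,\infty).
\]
Gronwall's inequality and \eqref{wder} prove \eqref{adj1}.

For \eqref{adj2}, take $x_0\ge0$; the case $x_0<0$ is symmetric. Put
\[
\bar h(t)=\int\varphi(r)\,h\bigl(t,x_0+(C_1+r)t\bigr)\,dr.
\]
For large $C_1$ this average is taken in the exterior region. We have $|h(t_0,x_0)-\bar h(t_0)|\le C_0[h]_{t_0}$. For $t<T$, \eqref{adj} and Lemma~\ref{lem:coercive} give
\[
|\partial_t\bar h|\le Ct^{-1/2}(\cE_*+\cG)^{1/2},\qquad\text{so}\qquad \int_s^{2s}|\partial_t\bar h|\,dt\le Cs^{1/2}[h]_s.
\]
On each exterior half-line, $\|h\|_{L^\infty}^2\le2\|h\|\|\partial_1h\|\le Ck^{-1}\cE_0$. Hence $|\bar h(T/4)|\le Ck^{-1/2}[h]_{T/4}$. Summing \eqref{adj1} over dyadic $s\le T/4$ gives \eqref{adj2}.
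\end{proof}

The estimate \eqref{adj2} is what allows perturbations with nonzero mass.

\section{Global stability and decay}\label{sec:global}

Norms are now taken over $\R^3$. The planar solution has bounded derivatives and stays near $U_*$. Hence the local theory of \cite{MN80,Kawashima} gives a unique solution $Z$ in the class of Theorem~\ref{thm:main}. It can be continued as long as $\|Z\|_{H^3}$ is finite and $\|Z\|_{L^\infty}$ is small.

Put $\varpi=t^{-1/4}+1-\chi(\xi/2)$. By Proposition~\ref{prop:coef} and Lemma~\ref{lem:deriv},
\begin{equation}\label{varpi}
|u|+|\partial_tU_b|+\sum_{i=1}^5|\partial_1^iU_b|\le C\delta\varpi^2.
\end{equation}
On an interval of existence $[t_0,t_*]$, define
\begin{align*}
\mathcal X^2&=\|Z\|_{H^3}^2+t\|\nabla_\perp Z\|_{H^1}^2,\\
\mathcal Y^2&=\|\nabla Z\|_{H^2}^2+t\|\nabla\nabla_\perp Z\|^2+\sum_{j=0}^1t^j\bigl(\|\varpi\nabla_\perp^jZ\|^2+\|\nabla_\perp^jZ_u\|^2\bigr),\\
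\cN^2&=\sup_{[t_0,t_*]}t^{-\eta}\mathcal X^2+\int_{t_0}^{t_*}t^{-\eta}\mathcal Y^2dt.
\end{align*}
We assume that $\cN$ is small, and we shall prove $\cN\le C_0(\varepsilon+\cN^2)$.

For $s\ge2$ put
\[
\|F\|_\sharp=\|F\|_{H^1}+\sqrt s\|\nabla_\perp F\|_{H^1},\qquad \|F\|_\flat=\|F\|_{H^2}+\sqrt s\|\nabla_\perp F\|,\qquad \lambda_s=(s^{-1}\log s)^{1/2}.
\]
The Cauchy--Schwarz inequality in Fourier variables gives
\begin{equation}\label{embed}
\|F\|_{L^\infty}\le C\lambda_s\|F\|_\sharp,\qquad \|F\|_{L^2_{x_1}L^\infty_{x_\perp}}\le C\lambda_s\|F\|_\flat,\qquad \|F\|_{L^\infty_{x_1}L^2_{x_\perp}}\le C\|F\|_{H^1}.
\end{equation}
With the Gagliardo--Nirenberg inequalities, it follows that
\begin{equation}\label{small}
\|Z\|_{L^\infty}\le C\cN t^{-1/2+\eta},\qquad
\|Z\|_{W^{1,\infty}}+\|Z\|_{W^{2,3}}\le C\|Z\|_{L^\infty}^{1/3}\|Z\|_{H^3}^{2/3}\le C\cN.
\end{equation}

\subsection{The physical energy}

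Let $\mathcal L[f]=\|(\varpi f_\rho,f_m,f_E)\|_{H^{-2}}$.

\begin{lemma}\label{lem:physical}
If $\cN$ is small, then
\[
\cN^2\le C_0\varepsilon^2+C\int_{t_0}^{t_*}t^{-\eta}\bigl(\mathcal L[f]^2+t\,\mathcal L[\nabla_\perp f]^2\bigr)dt.
\]
The part of the integral with $t\le16t_0$ is at most $C_0\varepsilon^2$.
\end{lemma}

\begin{proof}
Write the equations for $Z$ with their principal coefficients evaluated at $U_b$, keeping the transport term $Z_u\cdot\nabla Z_\rho$ on the left. We use the symmetrizer $\operatorname{diag}(R\theta/\rho,\rho,\rho c_v/\theta)$ and the usual small cross terms between $Z_u$ and $\nabla Z_\rho$. This defines energies $E_3\approx\|Z\|_{H^3}^2$ and $E_\perp\approx\|\nabla_\perp Z\|_{H^1}^2$. Their dissipations are
\[
D_3=\|\nabla Z\|_{H^2}^2+\|\nabla^4(Z_u,Z_\theta)\|^2,\qquad D_\perp=\|\nabla\nabla_\perp Z\|^2+\|\nabla^2\nabla_\perp(Z_u,Z_\theta)\|^2.
\]
We claim that
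\begin{equation}\label{phys}
\frac{dE_3}{dt}+cD_3\le C\delta\|\varpi Z\|^2,\qquad \frac{dE_\perp}{dt}+cD_\perp\le C\delta\|\varpi\nabla_\perp Z\|^2.
\end{equation}

Terms with a derivative of $U_b$ are controlled by \eqref{varpi}; note that $\nabla_\perp$ commutes with the linear part. The other nonlinear terms are smooth multiples of $Z\nabla Z$, $|\nabla Z_u|^2$ and $Z\nabla^2(Z_u,Z_\theta)$.

At positive order we integrate by parts once in the parabolic equations and in the density transport term. Each resulting product is estimated in $L^\infty\times L^2\times L^2$ or in $L^3\times L^6\times L^2$, with the first factor bounded by \eqref{small}. At order zero we use $\int|Z|^2|\nabla Z|\le C\|Z\|_{L^3}\|\nabla Z\|^2$ and its analogue with $\nabla^2Z$. For $E_\perp$, the terms quadratic in the undifferentiated $\nabla_\perp Z$ are first integrated by parts once. In this way the nonlinear terms are bounded by $C\cN D_3$ and $C\cN D_\perp$. This proves \eqref{phys}, without any smallness of $\|Z\|_{H^3}$.

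Next, we have $\hat\rho Z_u=f_m-uf_\rho\bn$ and $\hat\rho\nabla_\perp Z_u=\nabla_\perp f_m-(u\bn+Z_u)\nabla_\perp f_\rho$. Also $|u|+|Z_u|\le C\varpi$. Apply $\|F\|\le C(\|F\|_{H^{-2}}+\|\nabla F\|)$ to $\nabla_\perp^j(\varpi f_\rho,f_m,f_E)$. Using \eqref{varpi} and \eqref{small}, we get
\[
\|\varpi\nabla_\perp^jZ\|+\|\nabla_\perp^jZ_u\|\le C\mathcal L[\nabla_\perp^jf]+C\|\nabla\nabla_\perp^jZ\|,\qquad j=0,1.
\]
Since $\delta$ is small, the last term is absorbed in \eqref{phys}.

Multiply the two inequalities in \eqref{phys} by $t^{-\eta}$ and $t^{1-\eta}$, and use $E_\perp\le CD_3$. Integration proves the first assertion. The second follows from \eqref{phys} and Gronwall's inequality.
\end{proof}

\subsection{Transverse Fourier splitting and decay}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The planar assertions follow from Proposition~\ref{prop:planar}. Let $16t_0\le T\le t_*$ and $\Gamma=\sqrt T\nabla_\perp$. We claim that, for $j=0,1$,
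\begin{equation}\label{claim}
\Bigl(\int_T^{\min\{2T,t_*\}}\mathcal L[\Gamma^jf]^2dt\Bigr)^{1/2}\le C_0T^{n_0\beta}(\varepsilon+\cN^2).
\end{equation}

\step{Step 1: Duality.}
Take a smooth $\psi$ supported in this time interval, with norm one in $L^2_tH^2$. Put $\phi=(\varpi\psi_\rho,\psi_m,\psi_E)$. Since $\varpi=t^{-1/4}$ on the support of $\chi$, the function $\Theta(\zeta)$ of Proposition~\ref{prop:adjoint} has bounded $L^2(\R^2)$ norm. Let $h$ be the corresponding adjoint solution.

Apply Lemma~\ref{lem:dual} to $\Gamma^jh$. It expresses $\int\langle f,\Gamma^j\phi\rangle dt$ as the sum of $\langle f_0,\Gamma^jh(t_0)\rangle$ and the time integral of the nonlinear terms.

\step{Step 2: The initial datum.}
For $k\le1$ we use \eqref{adj2} and $\sup_\zeta\|\hat f_0(\cdot,\zeta)\|_{L^1(\R)}\le\varepsilon$. We have
\[
\int_{k\le1}(1+Tk^2)(T+k^{-1})e^{-ck^2T}d\zeta\le C.
\]
For $k\ge1$ we use \eqref{adj1} with $s=t_0$, \eqref{divcurl}, and $\|f_0\|\le\varepsilon$. There the factor $e^{-cT}$ absorbs all powers of $T$. Hence $|\langle f_0,\Gamma^jh(t_0)\rangle|\le C_0T^{n_0\beta}\varepsilon$.

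\step{Step 3: The nonlinear terms.}
Consider a dyadic interval $[s,2s]\cap[t_0,t_*]$. By Lemma~\ref{lem:coercive}, at each $\zeta$ the quantity $[h]_s$ controls
\[
\|e\|_{L^\infty_tL^2}+\|\nabla e\|_{L^2_tL^2}+s^{-1/4-\beta}\bigl(\|G\|_{L^\infty_tL^2}+\|\nabla G\|_{L^2_tL^2}\bigr).
\]
For a spatial norm $\mathbb X$, we therefore put
\[
\|N\|_{s,\mathbb X}=s^{1/4+\beta}\bigl(\|N_1\|_{L^1_t\mathbb X}+\|N_3\|_{L^2_t\mathbb X}\bigr)+\|N_2\|_{L^1_t\mathbb X}+\|N_4\|_{L^2_t\mathbb X}.
\]
By the definition of $\cN$, the following quantities are at most $Cs^{\eta/2}\cN$ on this interval:
\begin{itemize}
\item the $L^2_t$ norms of $Z_u$ and $s^{-1/4}Z$, in both $\|\cdot\|_\sharp$ and $\|\cdot\|_\flat$;
\item the $L^\infty_t$ norm of $Z$, in both $\|\cdot\|_\sharp$ and $\|\cdot\|_\flat$;
\item the $L^2_t$ norm of $\nabla Z_u$, in $\|\cdot\|_\flat$.
\end{itemize}
By Lemma~\ref{lem:dual}, and up to smooth bounded factors,
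\[
N_1\sim Z_uZ_u,\qquad N_2\sim Z_uZ+Z_u\nabla Z_u,\qquad N_3\sim ZZ_u,\qquad N_4\sim ZZ.
\]
The factor $s^{1/4}$ is thus lost only once in each term. For $N_1$ and $N_3$ it comes from $G$, and for $N_2$ and $N_4$ it comes from $Z$.

By \eqref{embed}, products satisfy
\[
\|F_1F_2\|_{L^2_{x_1}L^1_{x_\perp}}\le C\|F_1\|_{H^1}\|F_2\|,\qquad
\|(1,\sqrt s\nabla_\perp)(F_1F_2)\|\le C\lambda_s\|F_1\|_\sharp\|F_2\|_\flat.
\]
A derivative falling on a smooth factor gives an extra factor $\lambda_s\mathcal X\le1$. Hence
\begin{equation}\label{nl}
\|N\|_{s,L^2_{x_1}L^1_{x_\perp}}+\lambda_s^{-1}\|(1,\sqrt s\nabla_\perp)N\|_{s,L^2}\le Cs^{1/4+\beta+\eta}\cN^2.
\end{equation}

Suppose first that $s\le T/4$ and $k\le1$. The first norm in \eqref{nl} bounds the Fourier transform of $N$ uniformly in $\zeta$. The function $(1+\sqrt Tk)e^{-ck^2T}$ has $L^2(\R^2)$ norm $O(T^{-1/2})$. By \eqref{adj1}, the contribution is at most
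\[
C_0T^{n_0\beta}s^{-1/4+\beta+\eta}\cN^2.
\]
If $s>T/4$, or if $k\ge1$, we move $\Gamma^j$ onto $N$ and use Plancherel's theorem with the second norm in \eqref{nl}. When $s\le T/4$ and $k\ge1$, the factor $e^{-cT}$ absorbs the powers of $T/s$. In both cases we get the same bound, times $\sqrt{\log s}$. Since $\beta+\eta<1/4$, the sum over dyadic $s$ converges. This proves \eqref{claim}.

\step{Step 4: Conclusion.}
We choose $\beta$ so that $n_0\beta\le\eta/4$. Insert \eqref{claim} into Lemma~\ref{lem:physical} and sum over dyadic $T$. This gives
\[
\cN\le C_0(\varepsilon+\cN^2),
\]
with $C_0$ independent of $t_*$. The quantity $\cN$ is continuous in $t_*$ and is initially $O(\varepsilon)$. For small $\varepsilon$ it therefore remains at most $2C_0\varepsilon$, and the solution is global.

The first estimate in \eqref{main2} now follows from \eqref{small}. The second follows from the first and \eqref{main1}.
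\end{proof}

\end{document}
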